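# Instability of simplicial complexity, and the number of groups of bounded systolic area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the stability conjecture for simplicial complexity: there are hyperbolic groups with $\kappa(G*\mathbb Z)<\kappa(G)$. We also solve Gromov's counting problem for systolic area up to constants in the exponent: there are $\exp(\Theta(T\log^3T))$ groups with no free factor $\mathbb Z$ and systolic area at most $T$. Finally, we show that the systolic area of every non-free group lies between $c\kappa/\log^2\kappa$ and $C\kappa/\log\kappa$. In particular, it grows sublinearly under free powers.

## 1. Introduction

All groups are finitely presentable, and $F_s$ is the free group of rank $s$. The *simplicial complexity* $\kappa(G)$ is the least number of triangles in a finite connected simplicial 2-complex with fundamental group $G$. The *systolic area* $\sigma(G)$ is the infimum of $\operatorname{area}/\operatorname{sys}^2$ over such complexes with piecewise Riemannian metrics. Here $\operatorname{sys}$ is the length of a shortest non-contractible loop.

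**Stability.** Clearly $\kappa(G*\mathbb Z)\le\kappa(G)$. Babenko, Balacheff and Bulteau [BBB, §2.1] asked whether equality always holds, calling the question "open and fundamental". Borghini and Minian [BM] proved equality for surface groups, as evidence for the conjecture that it does. The conjecture is false.

**Theorem A.** *For every $r\ge1$ there is a torsion-free one-ended hyperbolic group $G$ with*
$$\kappa(G*F_s)\le\kappa(G)-s\qquad(1\le s\le r).$$

The proof computes $\kappa(G)$ exactly for an explicit family of groups.

**Counting.** Gromov [Gr, p. 337] asked how many groups have systolic area at most $T$. Since $\sigma(G*\mathbb Z)\le\sigma(G)$, one counts the set $\mathcal G(T)$ of isomorphism classes of such groups with no free factor $\mathbb Z$. Rudyak and Sabourau [RS] proved that this set is finite. The best previous bounds, from [RS] and [BBB] respectively, are
$$cT\le\log|\mathcal G(T)|\le Te^{C\sqrt{\log T}}.$$

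**Theorem B.** *There are constants $c,C>0$ such that, for all large $T$,*
$$c\,T\log^3T\le\log|\mathcal G(T)|\le C\,T\log^3T.$$

**Comparison.** The central theorem of [BBB] gives $2\pi\sigma\le\kappa\le\sigma e^{C\sqrt{\log(2+\sigma)}}$ for groups with no free factor $\mathbb Z$. For the same groups, Balacheff, Parlier and Sabourau [BPS] proved $\sigma\ge c\,b_1/\log^2(2+b_1)$, where $b_1$ is the first Betti number. We improve both sides of the comparison and remove the hypothesis on free factors.

**Theorem C.** *There are constants $c,C>0$ such that every non-free group satisfies*
$$c\,\frac{\kappa(G)}{\log^2\kappa(G)}\le\sigma(G)\le C\,\frac{\kappa(G)}{\log\kappa(G)}.$$

The lower bound has the optimal order. Indeed, surface groups of genus $g$ have $\kappa\asymp g$ and $\sigma=O(g/\log^2g)$ [BS].

It is shown in [BBB] that $\kappa(G^{*k})\asymp k$ for the free product of $k$ copies of a non-free group. The analogous question for $\sigma$ is described there as "completely open". That paper also gives $\kappa(\mathbb Z^k)\asymp k^2$ and $\kappa(\mathbb Z/k)\asymp\log k$. Theorem C therefore implies the following.

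**Corollary D.** *For every non-free group $G$, as $k\to\infty$,*
$$c_G\,\frac{k}{\log^2k}\le\sigma(G^{*k})\le C_G\,\frac{k}{\log k}.$$
*Moreover, $\sigma(\mathbb Z^k)=O(k^2/\log k)$ and $\sigma(\mathbb Z/k)=O(\log k/\log\log k)$.*

We do not settle the question of [RS] whether $\sigma(G*\mathbb Z)=\sigma(G)$. We also do not know whether the upper bound in Theorem C is optimal.

## 2. Proof of Theorem A

Gluing together two distant triangles of a complex saves one triangle and adds a free factor $\mathbb Z$. The difficulty is to find a complex that has distant triangles and is provably minimal. We construct a negatively curved complex $K$ and show, using the area of straightened triangles, that any minimal complex for $\pi_1K$ nearly contains the 1-skeleton of $K$. An Euler characteristic count then makes the comparison exact.

In this section coefficients are in $\mathbb F_2$, and chains and cochains are identified with sets of cells. We write $n_i(Y)$ for the number of $i$-simplices of $Y$. Given $r$, we choose in this order a large multiple $d$ of 3, a small angle $\theta$, and a large prime $p$.

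### 2.1. The complexes

Define a flag 2-complex $B$ with vertices coloured by $i\in\{1,2,3\}$. It has *ordinary* vertices $(i,u)$ for $u\in\{0,1\}^r$, and *special* vertices $a_i^{j,\epsilon}$ for $1\le j\le r$ and $\epsilon\in\{0,1\}$. Adjacent vertices have different colours, and two vertices of different colours are adjacent in exactly these cases:

- both are ordinary;
- they are $a_i^{j,\epsilon}$ and $(i',u)$, with $u_j=\epsilon$;
- both are special, with the same $(j,\epsilon)$.

The vertices $a_1^{j,\epsilon},a_2^{j,\epsilon},a_3^{j,\epsilon}$ span a *special triangle* $T^{j,\epsilon}$. A vertex of $T^{j,0}$ and a vertex of $T^{j,1}$ are called *opposite*.

Let $Q=SL_2(\mathbb F_p)$ and $m=|Q|$. Fix a basis $x_1,x_2,x_3,y$ of a free subgroup of $SL_2(\mathbb Z)$. The elements $y^kx_iy^{-k}$ also form a basis of a free subgroup. Assign to each non-special triangle $R$ of $B$ its own $d/3$ values of $k$, and let $S_R\subset Q$ be the reduction of the corresponding $d$ elements. For special $R$, put $S_R=\{1\}$.

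The complex $K$ has a copy of $Q$ over each ordinary vertex of $B$, and the single vertex $1\in Q$ over each special vertex. Two vertices are joined whenever they lie over adjacent vertices. Vertices $\omega_1,\omega_2,\omega_3$ over a triangle $R$, listed by colour, span a triangle exactly when $\omega_1\omega_2\omega_3\in S_R$. We use the words ordinary, special and opposite in $K$ too.

For large $d$ and then large $p$, the following hold, with $\Delta$ independent of $p$.

- **(K1)** Each edge lies in between $d$ and $\Delta$ triangles. Each vertex has at most $\Delta m$ neighbours.
- **(K2)** Opposite vertices are at graph distance at least 3. Any other two vertices have at least $m$ common neighbours.
- **(K3)** All vertex links have girth at least $g$, where $g\to\infty$ as $p\to\infty$.
- **(K4)** In a vertex link, any set $W$ of at most half the vertices has at least $4|W|$ outgoing edges.

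Properties (K1) and (K2) follow directly from the definition.

For (K3), rewrite $\omega_1\omega_2\omega_3=s$ as $\omega_1\omega_2=s\omega_3^{-1}$, or as $\omega_1=s(\omega_2\omega_3)^{-1}$. This gives coordinates on each link in which its edges have the form $(z,sz)$. So the link embeds in a $Q$-cover of a multigraph with one edge for each pair $(R,s)$, where $R$ contains the base vertex and $s\in S_R$. The edge labels come from distinct free generators, apart from at most one non-loop edge labelled 1. A cycle in the link therefore spells a nontrivial word, no longer than the cycle, that is trivial modulo $p$. This proves (K3).

For (K4), Bourgain and Gamburd [BG, Theorem 1] show that the generators of a non-elementary subgroup of $SL_2(\mathbb Z)$ give expander Cayley graphs of $SL_2(\mathbb F_p)$ for large $p$. Apply this to $x_1^{-1}x_2$ and $x_1^{-1}x_3$. It follows that the bipartite graphs with edges $(z,x_iz)$ are expanders. Conjugating the triple by $y^k$ gives an isomorphic graph.

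The ordinary part of each link in $B$ is connected. Hence the ordinary part of each link in $K$ is an edge-disjoint union of $d/3$ spanning subgraphs, each with expansion at least some $c(r)>0$. The link has at most $6r$ further vertices, each with at least $d$ ordinary neighbours. Thus (K4) holds for large $d$.

Let $G=\pi_1K$. Identify $T^{j,0}$ with $T^{j,1}$ for $j\le s$. By (K2), the quotient is a simplicial complex. It has $n_2(K)-s$ triangles and fundamental group $G*F_s$. We will prove that
$$\kappa(G)=n_2(K).\tag{1}$$

### 2.2. The universal cover

Make each triangle a hyperbolic equilateral triangle with angles $\theta$ and area $\alpha=\pi-3\theta$. Once $g\theta\ge2\pi$, the universal cover $\tilde K$ is CAT$(-1)$ [BH, II.5]. So $G$ is torsion-free and hyperbolic.

We use two facts about the graph metric on $\tilde K$, from [JS, Proposition 1.4 and §7].

- **(S1)** $\tilde K$ is flag and has no induced cycle of length between 4 and $g-1$.
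- **(S2)** If all vertices of a simplex are at distance $i\ge1$ from a vertex $o$, then their common neighbours at distance $i-1$ from $o$ span a nonempty simplex.

Call a set $E$ of edges of $\tilde K$ *sparse* if each edge outside $E$ lies in at most two triangles that contain an edge of $E$.

**Lemma 1.** *Let $E$ be sparse. Let $A$ be a finite set of edges such that every triangle in the coboundary $\delta A$ contains an edge of $E$. Then $A+\delta V\subset E$ for some finite set $V$ of vertices.*

*Proof.* Enumerate the vertices by non-decreasing distance from a base vertex. By (S2) and $\dim\tilde K=2$, each edge $xy$ lies in at most one triangle $xyz$ with $z$ earlier than both $x$ and $y$.

Suppose $A\not\subset E$. Let $x$ be the latest vertex that is the earlier endpoint of an edge of $A\setminus E$. In the link of $x$, keep the vertices $y$ later than $x$ with $xy\notin E$, and the edges $yz\notin E$ between them. Call this graph $\Lambda$.

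Each vertex of $\Lambda$ has lost at most three of its link edges. By (K4), each component of $\Lambda$ contains more than half the vertices of the link. So $\Lambda$ is connected.

If $yz$ is an edge of $\Lambda$, then $yz\notin A$ and $xyz\notin\delta A$. Thus $xy\in A$ if and only if $xz\in A$. It follows that $xy\in A$ for all $y\in\Lambda$. Replacing $A$ by $A+\delta x$ either finishes the proof or moves $x$ to an earlier vertex, so the process terminates. ∎

Taking $E=\emptyset$ gives $H^1_c(\tilde K)=0$, so $G$ is one-ended. Any set of at most two edges is sparse, and its coboundary is empty or has at least $d$ triangles. Hence **the classes $[t]\in H^2_c(\tilde K)$ of the triangles $t$ are nonzero and pairwise distinct.**

From now on, geodesics $[x,y]$ and distances $|xy|$ refer to the CAT$(-1)$ metric. A geodesic triangle bounds a unique finite 2-chain $\Phi$ in a subdivision of $\tilde K$, which we call its *filling*. By Reshetnyak's majorization theorem [AKP], the geodesic triangle also bounds a 1-Lipschitz image of its comparison triangle in $\mathbb H^2$. That image contains $\Phi$. This gives the familiar straightening estimate of Gromov and Thurston:
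$$\operatorname{area}\Phi\le\pi.\tag{2}$$

Mark on each edge the four points at distance $0.01$ or $0.02$ from its midpoint. Let $\eta>0$ be small. A geodesic $[x,y]$ *follows* an edge $e$ if it passes within $\eta$ of at least two marked points of $e$. Let $q,\bar q$ be the outermost two such points, with $q$ nearer to $x$. Then
$$|x\bar q|\ge|xq|+|q\bar q|-4\eta.\tag{3}$$
We say that $x$ *corresponds* to the endpoint of $e$ on the side of $q$, and $y$ to the other endpoint.

**Lemma 2.** *There is an absolute constant $\eta>0$ such that the following hold for all $\theta\le\eta^2/5$.*

*(a) A geodesic cannot follow two edges contained in the union of two adjacent triangles. In particular, the edges it follows form a sparse set.*

*(b) Let $x,y,z$ be vertices of $\tilde K$ whose filling $\Phi$ differs from a triangle $t$ of $\tilde K$ by a set of area at most $\eta^2$. Then the vertices of $t$ can be labelled $a,b,c$ so that $[x,y],[x,z],[y,z]$ follow $ab,ac,bc$, with $x,y,z$ corresponding to $a,b,c$ in each case.*

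*Proof.* (a) Two adjacent triangles form a convex hyperbolic quadrilateral in $\tilde K$. Two marked points on one edge and a marked point on another are not collinear, even in the limit $\theta\to0$. So the three points satisfy the triangle inequalities with a uniform margin. For small $\eta$ they cannot all lie within $\eta$ of a geodesic.

(b) The $\eta$-ball about a marked point of $t$ is a union of half-discs with a common diameter. If no side of $xyz$ meets this ball, then $\Phi$ meets it in an even number of half-discs, whereas $t$ meets it in one. This is impossible, because a half-disc has area greater than $\eta^2$.

By the pigeonhole principle, each edge of $t$ is followed by a side. By (a), this gives a bijection between edges and sides.

Suppose $[x,y]$ follows $ab$ and $[x,z]$ follows $ac$. Let $x$ correspond to $v\in\{a,b\}$ and $v'\in\{a,c\}$ respectively. It remains to show that $v=v'=a$.

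If this fails for a sequence with $\eta\to0$, pass to a limit in which $t$ is an ideal triangle. The functions $\cosh|x\,\cdot\,|$, normalized to equal 1 at the centre of $t$, subconverge to a function $u$. The function $\log u$ is 1-Lipschitz, and the CAT$(-1)$ inequality gives $u''\ge u$ along geodesics.

The distance from vertices to marked points tends to infinity. So (3) gives marked points $q,\bar q$ on $ab$ with $\log u(\bar q)=\log u(q)+|q\bar q|$. Thus the inequality $\log u(w)\ge\log u(\bar q)-|\bar qw|$ is an equality at $w=q$. Hence the derivative of $\log u$ at $q$, in a direction making angle $\psi$ with the direction to $v$, is at least $-\cos\psi$. For $w$ at distance $s$ in this direction, $u''\ge u$ yields
$$u(w)/u(q)\ge\cosh s-\cos\psi\sinh s=e^{b_v(w)-b_v(q)},$$
where $b_v$ is the Busemann function of $v$. The same holds for $v'$ and a marked point $q'$ on $ac$. Combining the two inequalities,
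$$0\ge\big(b_v(q')-b_v(q)\big)+\big(b_{v'}(q)-b_{v'}(q')\big).$$

Take $(a,b,c)=(\infty,0,1)$ in the upper half-plane. The limiting midpoints of $ab$ and $ac$ are $i$ and $1+i$. The first bracket is therefore within $0.04$ of $0$ if $v=a$, and within $0.04$ of $\log2$ if $v=b$. The second bracket behaves symmetrically. This forces $v=v'=a$, a contradiction. ∎

### 2.3. Approximate rigidity

Let $X$ be a simplicial complex with $\pi_1X=G$ and $n_2(X)=\kappa(G)$, with as few edges as possible. Put $\nu=n_2(K)-n_2(X)\ge0$.

Every edge of $X$ lies in at least two triangles. Indeed, an edge in exactly one triangle could be collapsed. An edge in no triangle is separating, since $G$ is one-ended, and could be contracted. In particular, every vertex has degree at least 3.

**Proposition 3.** *For suitable $\theta$ there is $C_0=C_0(r,d)$ such that, for large $p$, there is an equivariant map $h:\tilde K^{(0)}\to\tilde X^{(0)}$ with these properties:*

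1. *All but at most $C_0$ orbits of edges are sent to edges.*
2. *The induced map $K^{(0)}\to X^{(0)}$ identifies only opposite vertices.*

*Proof.* The constants in $O(\cdot)$ depend only on $r$ and $d$. In particular, they do not depend on $\theta$.

**Step 1: straightening.** Let $f:\tilde X^{(0)}\to\tilde K^{(0)}$ be equivariant. Send each edge to the geodesic between the images of its endpoints, and each triangle $\tau$ to the resulting filling $\Phi(\tau)$. This defines an equivariant chain map $\Phi$ into an equivariant subdivision of $\tilde K$.

Let $k(f)$ be the number of orbits of triangles $\tau$ for which $\Phi(\tau)$ is not a single triangle of $\tilde K$. Choose $f$ to minimize $k=k(f)$, and put $D=1+\theta k$.

Since $K$ is 2-dimensional, there is a cellular map $K\to X$ inducing the identity of $G$. Let $\Psi$ be the chain map of its lift, and put $c_\tau=[\Psi^*\tau]\in H_c^2(\tilde K)$. The composite $\Phi\Psi$ is equivariantly chain homotopic to subdivision, because $\tilde K$ is contractible. The actions are free and cocompact, so the duals of all these maps preserve finite supports. Consequently
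$$\sum_{\tau\supset\xi}c_\tau=0,\qquad\qquad\sum_{\tau:\,w\in\Phi(\tau)}c_\tau=[t],\tag{4}$$
for every edge $\xi$ of $\tilde X$ and every generic point $w$ of a triangle $t$ of $\tilde K$.

Let $\mu(w)$ be the number of triangles $\tau$ with $w\in\Phi(\tau)$. Since $[t]\ne0$, we have $\mu\ge1$. By (2), $\int_K\mu\le\alpha n_2(X)+3\theta k$. Hence
$$\alpha\nu+\operatorname{area}_K\{\mu\ge2\}\le3\theta k.\tag{5}$$

Let $P(\tau)=\Phi(\tau)\cap\{\mu=1\}$. If $P(\tau)$ contains a generic point of $t$, then $c_\tau=[t]$ by (4). Since the classes $[t]$ are distinct, $P(\tau)$ lies in a single triangle, up to measure zero. Therefore the terms of
$$\sum_{\tau\subset X}\big(\alpha-\operatorname{area}P(\tau)\big)\le\operatorname{area}_K\{\mu\ge2\}\le3\theta k$$
are nonnegative.

Call $\tau$ *good* if $\operatorname{area}P(\tau)>\alpha-\eta^2/5$. All but $O(D)$ triangles of $X$ are good. For good $\tau$, let $t(\tau)$ be the triangle containing $P(\tau)$. The map $\tau\mapsto t(\tau)$ is injective, because the sets $P(\tau)$ are disjoint.

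The filling $\Phi(\tau)$ differs from $t=t(\tau)$ by area at most $3\theta+2\eta^2/5\le\eta^2$. So Lemma 2(b) gives a simplicial isomorphism $h_t:t\to\tau$.

**Step 2: edges.** The map $\Phi_*:H_2(X)\to H_2(K)$ is onto. Let $\beta$ be the dimension of its kernel. A cycle in the kernel contains no good triangle $\tau$, since nothing could cancel $P(\tau)$. Thus $\beta=O(D)$. Also $\nu=O(D)$ by (5).

Since $X$ and $K$ have the same first homology, $\chi(X)=\chi(K)+\beta$. Equivalently,
$$n_1(X)-n_0(X)=n_1(K)-n_0(K)-\nu-\beta.\tag{6}$$

Call an edge $\xi$ of $\tilde X$ *clean* if all triangles containing it are good. All but $O(D)$ edges of $X$ are clean. For clean $\xi$, the nonempty set $\{t(\tau):\tau\supset\xi\}$ is the coboundary of a finite cochain, by (4). Each of its triangles contains an edge followed by the geodesic $\Phi(\xi)$. By Lemmas 1 and 2(a), it contains *all* the triangles at some such edge $e$.

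Choose one such $e$ for each clean $\xi$, equivariantly, and call $e$ *matched* to $\xi$. The maps $h_t$ for $t\supset e$ restrict to the same isomorphism $h_e:e\to\xi$. Distinct clean edges give distinct matched edges, because two triangles of $\tilde X$ share at most one edge. By (6), the number $b$ of unmatched edges of $K$ satisfies
$$b\le n_0(K)-n_0(X)+O(D).\tag{7}$$

**Step 3: vertices.** Fix a vertex $x$ of $\tilde K$. If $xy$ is matched, label the vertex $y$ of the link of $x$ by $h_{xy}(x)$. Adjacent labelled vertices $y,z$ have the same label, namely $h_{xyz}(x)$. Let $h(x)$ be a most frequent label, or any vertex if there are no labels. Make these choices equivariantly.

Each other label occupies at most half of the link, and its outgoing edges end at unlabelled vertices. By (K1) and (K4), the number of vertices with other labels is at most $\Delta$ times the number of unlabelled vertices.

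Call $e$ *regular* if it is matched and $h_e$ agrees with $h$ at both endpoints. We have shown that the number $b'$ of irregular edges of $K$ is $O(b)$.

Call a vertex of $K$ *heavy* if it meets at least $m/2$ irregular edges. There are at most $4b'/m$ heavy vertices. Let $x,x'$ be distinct vertices of $K$, neither heavy and not opposite. By (K2), they have a common neighbour $y$ with $xy$ and $x'y$ regular. These edges are matched to distinct edges of $X$. Since $X$ is simplicial,
$$h(x)\ne h(x')\quad\text{in }X.\tag{8}$$
It follows that $n_0(K)-n_0(X)\le4b'/m+6r$. With (7), this gives $b'=O(b'/m+D)$. So $b'=O(D)$ for large $p$.

**Step 4: improving $f$.** By (8), there is an equivariant map $f':\tilde X^{(0)}\to\tilde K^{(0)}$ with $f'h(x)=x$ for all ordinary non-heavy vertices $x$. Let $\Phi'$ denote its fillings.

All but $O(D)$ triangles $t$ of $K$ have three regular edges, no heavy vertex, and at most one special vertex. Their images $h(t)$ are distinct triangles of $X$. If such a $t$ has no special vertex, then $\Phi'(h(t))=t$.

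Otherwise lift it to $t=xyz$, where $x$ is a fixed lift of the special vertex, and put $w=f'h(x)$. If $[y,w]$ and $[z,w]$ pass through $x$, then again $\Phi'(h(t))=t$. This can fail only if $w\ne x$ and $y$ or $z$ is at angular distance less than $\pi$ from the direction of $[x,w]$. Link edges have length $\theta$ and link degrees are at most $\Delta$. So there are at most $C(r,d,\theta)$ exceptions.

Since $n_2(X)\le n_2(K)$, we obtain
$$k\le k(f')\le O(1+\theta k)+C(r,d,\theta).$$
Fix $\theta$ so small that the coefficient of $k$ on the right is at most $1/2$. Then $k$, $D$ and $b'$ are bounded independently of $p$. This proves the first assertion. For large $p$ there are no heavy vertices, so (8) proves the second. ∎

### 2.4. The exact count

Call an edge of $K$ *kept* if $h$ sends its lifts to edges. Let $\ell\le C_0$ be the number of other edges. Call the images in $X$ of vertices and kept edges *old*, and all other vertices and edges *new*. Let $N$ be the number of new edges.

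Each vertex of $X$ or $\tilde X$ has at most two preimages under $h$. Call it *double* if it has two. There are at most $3r$ double vertices in $X$.

By (K2), two kept edges can have the same image only if they lie in $T^{j,0}$ and $T^{j,1}$ for some $j$. If $h$ identifies $i\le3$ pairs of vertices of these triangles, it identifies at most $\binom i2\le i$ pairs of their edges. Hence
$$\#\{\text{old edges}\}-\#\{\text{old vertices}\}\ge n_1(K)-n_0(K)-\ell.$$
Each new vertex meets at least three new edges, so there are at most $2N/3$ new vertices. Now (6) gives
$$\nu+\beta+N/3\le\ell.\tag{9}$$

It suffices to prove that $\ell=0$. Suppose $\ell\ge1$. Call a triangle of $X$ *extra* if its lifts are not images of triangles of $\tilde K$. We claim that there are at most $C_r\ell$ extra triangles, with $C_r$ **independent of $d$**.

By (S2), two non-adjacent vertices of $\tilde K$ have at most two common neighbours. Similarly, two vertices at graph distance 3 are joined by at most four paths of length 3. By (S1), any set $W$ of fewer than $g$ vertices spans a chordal graph with no 4-clique, and hence spans at most $2|W|$ edges. We now count the extra triangles by their number of new edges.

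*Three new edges.* These triangles form a complex $Y$ with at most $N^3\le(3C_0)^3$ triangles. By (2), a 2-cycle in $Y$ maps to a 2-cycle of bounded area in $K$. A nonzero 2-cycle in $K$ has at least $g$ triangles. So $H_2(Y)\subset\ker\Phi_*$ for large $p$, and $n_2(Y)\le N+\beta$.

*Two new edges.* Fix a vertex $w$ of $\tilde X$, and let $W$ be the $h$-preimage of the set of its neighbours along new edges. Then $|W|\le2N<g$. A triangle whose two new edges meet at $w$ has as its third edge the image of an edge spanned by $W$. Summing over the vertices of $X$ gives at most $8N$ triangles.

*One new edge.* Any edge $ww'$ of $\tilde X$ lies in at most $3r+8$ extra triangles $ww'z$ with $wz$ and $w'z$ old. Indeed, at most $3r$ of them have $z$ double, since $X$ is simplicial. Otherwise the unique preimage of $z$ is a common neighbour of a preimage of $w$ and a preimage of $w'$. These two preimages are non-adjacent, since the triangle is extra and $\tilde K$ is flag. That leaves at most $4\cdot2$ choices. So this case contributes at most $(3r+8)N$ triangles.

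*No new edges.* The preceding argument bounds the number of these extra triangles with at least two double vertices by $\binom{3r}2(3r+8)$. For any other one, the boundary comes from a non-closed path of length 3 in $\tilde K$ joining the two preimages of a double vertex. These preimages are at graph distance at least 3 by (K2). So there are at most $12r$ such triangles.

Together with (9), these bounds prove the claim.

At least $d\ell/3$ triangles of $K$ contain an edge that is not kept. Therefore
$$n_2(X)\le n_2(K)-d\ell/3+C_r\ell,$$
which says that $\nu\ge(d/3-C_r)\ell$. For $d>3(C_r+1)$ this contradicts (9). Hence $\ell=0$, and then $\nu=0$. This proves (1) and Theorem A. ∎

## 3. The lower bound in Theorem C

We use Papasoglu's minimal separators [Pa] and Alpert's colouring by strata [Al]. Zhang [Zh] combined these with well-separated clusters to bound the simplicial volume of manifolds. We adapt that argument to 2-complexes and show that it recovers the whole fundamental group.

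Let $X$ have fundamental group $G$, systole 1 and area $A$. By approximation, we may assume that the metric is piecewise flat. The distance to a finite set is then semialgebraic, since shortest paths have a bounded number of straight segments [BH, I.7]. Call a set *small* if its diameter in $X$ is at most $1/10$.

Consider compact semialgebraic sets $Z\subset X$ of dimension at most 1 that meet the 1-skeleton in a finite set and whose complementary components are small. After a fine subdivision of $X$, the dual graph is such a set. Choose $Z$ with length within 1 of the infimum.

Call a point of $Z$ *generic* if it is interior to a triangle and $Z$ is locally an arc through it. Choose a set $P$ of generic points, of least cardinality $N$, such that the components of $Z\setminus P$ are small.

**Claim 1: $\kappa(G)\le4N$.** The *strata* are the points of $P$ and the components of $Z\setminus P$ and $X\setminus Z$. Triangulate $X$ with $Z$ and $P$ as subcomplexes, so finely that the barycentric subdivision $X'$ has edges of length at most $1/10$. Sending each vertex of $X'$ to its stratum defines a simplicial map $q$ onto a complex $Y$ whose vertices are the strata.

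A triangle of $Y$ comes from a flag consisting of a point of $P$, an edge of $Z$ and a triangle. There are four such flags at each point of $P$, so $Y$ has at most $4N$ triangles.

The fibres of $q$ over vertices are connected, and each edge of $Y$ is the image of an edge. So $q$ is onto on $\pi_1$.

To prove injectivity, define $\psi:Y\to X$ by sending each vertex to a point of its stratum and each edge to a shortest path. These paths have length at most $1/5$. Loops shorter than 1 are contractible, so $\psi$ extends over the triangles. Join each vertex $v$ of $X'$ to $\psi q(v)$ by a shortest path. Each edge of $X'$ then gives a loop of length at most $1/2$. Hence $\psi q$ is homotopic to the inclusion on the 1-skeleton, and $\pi_1Y\cong G$.

**Claim 2: $N\le C(A+1)\log^2(N+2)$.** Assume $N\ge1$, and put $\rho=1/(40(\log_2N+1))$. Pick a point of $P$, and let $P_i$ be the set of points of $P$ within $2i\rho$ of it. For some $0\le i\le\log_2N$ we have $|P_{i+1}|\le2|P_i|$. Keep $P_i$ as a cluster, remove $P_{i+1}$, and repeat with the remaining points.

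The union $S$ of the clusters has $|S|\ge N/2$. The $\rho$-neighbourhoods of the clusters are disjoint and small. Let $u$ be the distance to $S$.

For almost every $t<\rho$, replacing $P\cap\{u<t\}$ by $Z\cap\{u=t\}$ gives a competitor for $P$. Hence $|Z\cap\{u=t\}|\ge N/2$. By the coarea inequality,
$$\operatorname{length}(Z\cap\{u<t\})\ge tN/2.$$
Similarly, for almost every $t<\rho$, replacing $Z\cap\{u<t\}$ by $\{u=t\}$ gives a competitor for $Z$. So $\operatorname{length}\{u=t\}\ge tN/2-1$. Integrating again gives $A\ge\rho^2N/4-\rho$, which proves the claim.

The two claims give
$$\kappa(G)\le C\,(1+\sigma(G))\log^2(2+\sigma(G)).\tag{10}$$
For non-free groups, $\pi/16\le\sigma\le\kappa/2\pi$ by [RS] and [BBB]. So (10) implies the lower bound in Theorem C. ∎

## 4. The upper bound in Theorem C

Babenko and Balacheff [BB] used graphs of large girth to save a logarithm for multiples of a homology class. The following construction saves a logarithm for an arbitrary presentation. We may assume that $\kappa=\kappa(G)$ is large.

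Collapsing a spanning tree in a minimal complex gives a presentation with at most $\kappa$ nonempty relators, each of length at most 3. Replace the occurrences of each generator $x$ by new generators $x_1,x_2,\dots$, and add the relations $x_i=x_{i+1}$. Now each generator occurs at most three times. Generators that do not occur may be discarded, since wedging on long circles costs no area. Adding generators with relators of length 1 if necessary, we may assume that the total relator length is $M/2$, with $M\asymp\kappa$. Put $L=\lfloor\frac1{10}\log M\rfloor$.

Take one unit segment for each letter of each relator, oriented along its generator. Join the $M$ endpoints, in some order, by a path $P$ with $M-1$ new edges. Let $\Theta$ be the resulting graph. Form two spaces:

- $X_0$ is obtained from $\Theta$ by identifying the segments that carry the same generator.
- $X_1$ is obtained from $\Theta$ by closing up the segments of each relator into a circle that spells the relator, and filling that circle with a hemisphere.

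Each $X_i$ consists of disjoint contractible *blocks* (segments or discs) joined by the edges of $P$. Each block receives at most six of the $M$ endpoints. Contracting the blocks gives a multigraph.

Order the endpoints uniformly at random. A potential $j$-cycle in either multigraph is specified by an entry point and an exit point in each of $j$ blocks. There are at most $(6M)^j$ choices. For $j\le L$, the probability that $j$ given distinct pairs are all consecutive is at most
$$2^j(M-j)!/M!\le(4/M)^j.$$
So for some ordering, the two multigraphs have $O(24^L)=O(M^{1/3})$ cycles with at most $L$ edges.

Give one edge of each such cycle length $L$, and give all other edges of $P$ length 1. Then $\Theta$ has total length $O(M)$. A loop of length less than $L$ in $X_i$ is contractible, because the edges of $P$ that it traverses form a forest in the multigraph.

Join $X_0$ to $X_1$ by the cylinder $\Theta\times[0,L]$, using the natural maps $\Theta\to X_i$. Let $P_i\subset X_i$ be the image of $P$. Attach a cylinder $P_i\times[0,L]$ along $P_i$, and cone off its far end using flat triangles with legs of length $L$. The resulting complex $X$ has area $O(ML)$.

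The union of $P\times[0,L]$ and the two capped cylinders is homotopy equivalent to the suspension of $P$, so it is contractible. Collapsing it turns $X_0$ into the rose on the generators. Each relator disc is then attached to the rose through one bigon for each letter. This is the presentation complex, so $\pi_1X=G$.

A loop of length less than $L$ cannot cross any of the three cylinders. It can therefore be pushed into $X_0$, $X_1$ or one of the cones without increasing its length, and so it is contractible. Hence $\operatorname{sys}X\ge L$, and
$$\sigma(G)=O(M/L)=O(\kappa/\log\kappa).\qquad∎$$

## 5. Proof of Theorem B

For $n\ge2$, there are at most $2^{6n\log_2n}$ groups with no free factor $\mathbb Z$ and $\kappa\le n$ [BBB, Theorem 1.3]. By (10), groups in $\mathcal G(T)$ have $\kappa=O(T\log^2T)$. This proves the upper bound.

For the lower bound we construct, for large $N$, at least $N!/(2\cdot16^N)$ groups with no free factor $\mathbb Z$ and with $\sigma=O(N/\log^2N)$. Taking $N=\lfloor cT\log^2T\rfloor$ with $c$ small then finishes the proof.

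Let $F=F(a,b)$ and $w=a^2b^2ab^{-1}$. In the Cayley tree $\mathcal T$ of $F$, call the translates of the axis of $w$ *lines*. The cyclic word $w$ makes each of the six possible turns exactly once. So every reduced path of length 2 lies on exactly one line. In particular, distinct lines share at most one edge.

A transitive pair of permutations $a,b$ of $N$ points defines a Schreier graph $\Gamma=H\backslash\mathcal T$. The cycles of the permutation $w$ give closed curves in $\Gamma$, represented by elements $w_1,\dots,w_k\in H$. These generate the $H$-stabilizers of lines, one from each $H$-orbit. Define
$$G_\Gamma=\langle H,z_1,\dots,z_k\mid z_i^2,\ [z_i,w_i]\rangle.$$

**Lemma 4.** *The group $G_\Gamma$ has no free factor $\mathbb Z$, and it determines the graph $\Gamma$ up to isomorphism.*

*Proof.* We use cuts of line patterns, as in [CM]. We claim that a partition of $\partial\mathcal T$ into two nonempty clopen sets separates the ends of at least three lines, with equality exactly for the partitions defined by edges.

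Take a minimal nonempty finite subtree such that the ends of each complementary branch lie in one part. If it is a single vertex, the four branches split as $1+3$ or $2+2$. The first case is an edge partition and separates three lines. The second separates four. Otherwise the subtree has at least two leaves. By minimality, the three outer branches at a leaf do not all belong to the same part. Each leaf therefore contributes two separated lines, giving at least four. This proves the claim.

The group $G_\Gamma$ is the amalgam of $H$ with the groups $\langle w_i\rangle\times\langle z_i\rangle$ over the subgroups $\langle w_i\rangle$. Its nontrivial torsion elements are the conjugates of the $z_i$. The edge groups are torsion-free, so $z_i$ fixes just one vertex of the Bass–Serre tree. Its centralizer is therefore $\langle w_i\rangle\times\langle z_i\rangle$.

Thus $H$ is the quotient of $G_\Gamma$ by the subgroup generated by torsion, and the line stabilizers are the images of the centralizers of involutions. So $G_\Gamma$ determines the $H$-space $\partial H=\partial\mathcal T$ together with the pairs of ends of lines. By the claim, it determines the half-trees, ordered by inclusion. These determine $\mathcal T$ with its $H$-action, and hence $\Gamma$.

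If $G_\Gamma=G'*\mathbb Z$, all centralizers of involutions are conjugate into $G'$. Then $H=H'*\mathbb Z$ with every $w_i$ conjugate into $H'$. In the Cayley tree of an adapted basis, an edge labelled by the generator of $\mathbb Z$ gives a partition of $\partial H$ that separates no line. This contradicts the claim. ∎

**Lemma 5.** *For large $N$, at least half of all pairs of permutations are transitive and satisfy $\sigma(G_\Gamma)=O(N/\log^2N)$.*

*Proof.* Put $L=\lfloor\frac1{10}\log N\rfloor$ and $\Lambda=\langle a,b,c\mid[c,w]\rangle$. Let $\rho:\Lambda\to F$ fix $a$ and $b$ and send $c$ to $w^L$.

We first check, following Baumslag [Ba], that $\rho$ kills no nontrivial element of word length at most $L$. Write such an element as $u_0c^{p_1}u_1\cdots c^{p_j}u_j$, with $u_i\in F$, $\sum|u_i|\le L$, $p_i\ne0$, and $u_i\notin\langle w\rangle$ for $0<i<j$. The case $j=0$ is clear. Otherwise each block $w^{Lp_i}$ has length at least $6L$. Since distinct lines share at most one edge, free reduction removes at most $L+1$ letters from each end of a block. So the image is nontrivial.

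Choose the permutations independently and uniformly. A nontrivial reduced word of length $l\le N/2$ has at most $2l^2$ fixed points in expectation. To see this, expose the trajectory of a point. Until the first repetition, each step hits an earlier point with probability at most $l/(N-l)$.

Call a point *bad* if it is fixed by $\rho(\lambda)$ for some nontrivial $\lambda\in\Lambda$ of length at most $L$. The expected number of bad points is $O(7^LL^4)=o(\sqrt N)$. The expected number of cycles of $w$ of length at most $L^4$ is $O(L^{12})$. The probability of intransitivity is at most $\sum_{1\le j\le N/2}\binom Nj^{-1}=o(1)$. So at least half of the pairs are transitive, have at most $\sqrt N$ bad points, and have $k\le2N/L^4$. Fix such a pair.

Let $Y$ be the $N$-sheeted cover of the presentation complex of $\Lambda$ given by the action through $\rho$. It consists of $\Gamma$ with a torus attached along each curve $w_i$. For a cycle of length $n_i$, the lattice of this torus has basis $w^{n_i}$ and $cw^{-L}$. Hence
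$$\pi_1Y=\langle H,z_1,\dots,z_k\mid[z_i,w_i]\rangle,$$
where $z_i$ is represented by a lift of $cw^{-L}$, which has $6L+1$ edges. Attach discs along the loops $z_i^2$ to obtain a complex $X$ with $\pi_1X=G_\Gamma$.

Give the edges at bad vertices length $L$, and all other edges length 1. Make each 2-cell a round hemisphere on its boundary. Then
$$\operatorname{area}X=O(N+\sqrt N\,L^2+kL^4)=O(N).$$

Every loop can be homotoped to an edge loop without increasing its length. A non-contractible edge loop spells a nontrivial element of $\Lambda$. Either it has more than $L$ edges, or its base vertex is bad. In both cases its length is at least $L$. So $\sigma(G_\Gamma)=O(N/L^2)$. ∎

A given graph arises from at most $N!\,4^{2N}$ pairs of permutations, since a pair is specified by numbering the vertices and then orienting and labelling the $2N$ edges. Lemmas 4 and 5 therefore give at least $N!/(2\cdot16^N)$ pairwise non-isomorphic groups with the required properties. This proves Theorem B. ∎
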